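# Differences of singular moduli have many prime factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x_1\ne x_2$ be singular moduli of arbitrary discriminants $d_1,d_2$. We prove that at least $c_0(d_1d_2)^\delta$ distinct primes divide the norm of $x_1-x_2$, where $c_0,\delta>0$ are absolute and effective. This proves Campagna's uniformity conjecture for singular $S$-units, and its extension in which both singular moduli vary.

## 1. Introduction

A *singular modulus* is the $j$-invariant of an elliptic curve with complex multiplication. Its discriminant is that of the endomorphism ring. For a nonzero algebraic integer $\xi$, let $\omega(\xi)$ be the number of primes dividing its norm. If they all lie in a set $S$, then $\xi$ is an *$S$-unit*.

Gross and Zagier [GZ] factored the norm of $x_1-x_2$ for coprime fundamental discriminants, and Roskam [Ro] did the same for class invariants of level 2 and 3. These formulas bound the prime factors from above, but do not visibly show that many primes occur. The best previous results in that direction are the following.

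- Habegger [Ha] proved that only finitely many singular moduli are units. Bilu, Habegger and Kühne [BHK] proved that none is.
- Li [Li] proved that $\omega(x_1-x_2)\ge1$ for all $x_1\neq x_2$.
- Herrero, Menares and Rivera-Letelier [HMR] proved that, for *fixed* $x_2$ and *fixed* finite $S$, only finitely many differences $x_1-x_2$ are $S$-units. Their proof gives no bound.
- Campagna [Ca] obtained effective bounds for fixed $x_2$ and special sets $S$ containing at most two primes of supersingular reduction.

Campagna's *uniformity conjecture* [Ca, Conjecture 7.1] states that, for each $s$, only finitely many singular moduli are $S$-units for some $S$ with $|S|=s$.

**Theorem A.** *There are effectively computable absolute constants $c_0,\delta>0$ such that any two distinct singular moduli $x_1,x_2$, of discriminants $d_1,d_2$, satisfy*
$$\omega(x_1-x_2)\ \ge\ c_0\,(d_1d_2)^{\delta}.$$

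The discriminants need not be fundamental, coprime or distinct.

**Corollary.**

1. *If $x_1-x_2$ is an $S$-unit, then $d_1d_2\le(|S|/c_0)^{1/\delta}$. Taking $x_2=0$ proves the uniformity conjecture.*
2. *If $\Phi_n$ is the classical modular polynomial and $\Phi_n(x_1,x_2)\ne0$, then $\omega(\Phi_n(x_1,x_2))\ge c_0(n^2d_1d_2)^\delta$.*

Part 2 holds because $\Phi_n(x_1,x_2)$ has a factor $x_1-y$ with $y$ of discriminant $n^2d_2$.

Theorem A uses only published results. Our second theorem finds the true exponent for resultants, using:

> **(Z)** There is $\sigma_0<1$ such that no quadratic Dirichlet $L$-function vanishes in $\Re s>\sigma_0$.

This is part of the quasi-Riemann hypothesis, whose proof with $\sigma_0=7/8$ is given in the recent preprint [OAI]. We have not verified that work, so we state (Z) as a hypothesis.

**Theorem B.** *Suppose that $d_1d_2$ is not a square, and let $J$ be the resultant of the Hilbert class polynomials of discriminants $d_1,d_2$. Then $\omega(J)\le\frac12\sqrt{d_1d_2}+1$. If (Z) holds, then $\omega(J)\gg_\varepsilon(d_1d_2)^{1/2-\varepsilon}$.*

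Thus $\delta$ cannot exceed $1/2$. Under (Z), $\omega(x)=|d|^{1/2+o(1)}$ for singular moduli $x$ of discriminant $d$ with CM field other than $\mathbb Q(\sqrt{-3})$.

**Method.** We take from [GZ] and [Ro] the idea of sorting pairs of CM points by an integer invariant $t$. The number of pairs with given $t$ is then a product of local factors governed by $(d_1d_2-t^2)/4$. We bound the resulting sums with a sieve, losing only a constant factor. A prime $p$ turns out to contribute about $(\log p)/p$ at most to a height that is $\gg\log d_1d_2$, so many primes are needed.

Comparing heights with local terms is the strategy of [Ha, BHK, HMR], and the use of canonical isogenies in §7 follows [HMR]. Khayutin [Kh] used upper-bound sieves for correlations of CM points.

**Notation.** The letters $\ell,p$ denote primes. Implied constants and $C$ are effective and absolute, apart from dependence on $\varepsilon$ and on indicated parameters. Put $X=d_1d_2$, $g=\gcd(d_1,d_2)$, $K_i=\mathbb Q(\sqrt{d_i})$ and $\chi_i=(\frac{d_i}{\cdot})$. Let $f_i$ be the conductor of $d_i$. There are two cases.

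- **Case I:** $K_1\ne K_2$. Put $D=X$.
- **Case II:** $K_1=K_2=K$. Put $D=\operatorname{lcm}(|d_1|,|d_2|)$ and $\chi=(\frac{-D}{\cdot})$.

## 2. Analytic preliminaries

Let $F\in\mathbb Z[b]$ have degree at most 2 and content prime to $\ell$. Factoring $F$ into primitive linear factors over $\overline{\mathbb Z}_\ell$ shows that
$$\ell^v\mid F(b)\ \text{ confines } b \text{ to at most two classes modulo }\ell^{\lceil v/2\rceil}.\tag{2.1}$$

The next lemma is a weighted variant of the bounds of Shiu [Sh] and Henriot [He], proved by Erdős's method.

**Lemma 1.** *Let $A\ge1$ and $Y\ge2$. Let $F\in\mathbb Z[b]$ be quadratic, and let $\mathcal P$ be a set of primes not dividing its content. Let $f$ be multiplicative, with $0\le f(\ell^v)\le(v+1)^A$, and $f(\ell^v)=1$ for $\ell\notin\mathcal P$. Let $W\ge0$ be supported where $0<|F(b)|\le Y^A$. Suppose that, for some $Z\ge0$,*
$$\Big|\sum_{b\equiv r\ (n)}W(b)-\frac Zn\Big|\le AY^{3/4}$$
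*for all $r$ and all $n$ composed of primes of $\mathcal P$. Then*
$$\sum_bW(b)f(|F(b)|)\ll_A Z\prod_{2<\ell\le Y}\mu_\ell+Y^{7/8},$$
*where $\mu_\ell$ is the mean of $f(\ell^{v_\ell(F(b))})$ over $b\in\mathbb Z_\ell$.*

*Proof.* By (2.1), $1-2/\ell\le\mu_\ell\le1+O(1/\ell)$. Put $U=Y^{1/100}$. Order the prime powers in the $\mathcal P$-part of $F(b)$ by their primes, and write that part as $nn'$, where $n$ is the longest initial product not exceeding $U$. Let $\ell_0$ be the least prime factor of $n'$, with $\ell_0=\infty$ if $n'=1$.

Let $\varrho(n)$ be the density of $b$ with $v_\ell(F(b))=v_\ell(n)$ for all $\ell\mid n$. Let $r_\ell$ be the number of roots of $F$ modulo $\ell$. For $V\le U^{1/8}$, the upper-bound sieve of dimension 2 and level $U$ shows that the $b$ with given $n$ and $\ell_0>V$ have total weight
$$\ll Z\varrho(n)\prod_{2<\ell\le V,\ \ell\in\mathcal P,\ \ell\nmid n}\Big(1-\frac{r_\ell}\ell\Big)+U^4Y^{3/4}.\tag{2.2}$$
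Since $f(|F(b)|)\ll Y^\varepsilon$, these error terms contribute $O(Y^{7/8})$ in total below.

If $\ell_0>U^{1/8}$, then $f(n')\ll1$. Multiplying (2.2) by $f(n)$ and summing over $n$ gives the required bound.

Fix a large constant $M$ and put $L_0=e^{8M}$. Consider the $b$ for which $nn'$ is divisible by some $\ell^v>U^{1/2}$ with $\ell\le U^{1/8}$, or by some $\ell^v>U^{1/(2L_0)}$ with $\ell\le L_0$. By (2.1) they have weight $\ll ZY^{-c}+Y^{4/5}$ for some $c=c(M)>0$. They are therefore negligible.

All remaining $b$ have $n>U^{1/2}$ and $\ell_0>L_0$, with $U^{1/(s+1)}<\ell_0\le U^{1/s}$ for some integer $s\ge8$. Then $f(n')\le C_A^s$, and $n$ is $U^{1/s}$-smooth. Apply (2.2) with $V=U^{1/(s+1)}$, and insert the factor $(n/U^{1/2})^\tau\ge1$, where $\tau=Ms/\log U\le1/8$. By (2.1), the factor $n^\tau$ multiplies the Euler product by $O_M(1)$. So this range contributes
$$\ll_M C_A^s\,e^{-Ms/2}s^2\,Z\prod_{2<\ell\le Y}\mu_\ell .$$
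Choose $M$ with $e^{M/2}\ge2C_A$ and sum over $s$. ∎

For a real nonprincipal character $\psi$ modulo $n$, let $s_\psi$ be the largest zero of $L(s,\psi)$ in $[\frac12,1)$, or $\frac12$ if there is none. Put
$$T_\psi=\frac1{1-s_\psi},\qquad P(V,\psi)=\prod_{\ell\le V}\Big(1+\frac{\psi(\ell)}\ell\Big).$$
By [MV, Theorem 11.4], $\frac{L'}L(s,\psi)=(s-s_\psi)^{-1}+O(\log n)$ for real $s\ge1$. Integrating from $1$ to $1+1/\log V$ gives
$$P(V,\psi)\asymp_A L(1,\psi)\Big(1+\frac{T_\psi}{\log V}\Big)\qquad(V\ge2,\ n\le V^A).\tag{2.3}$$

Define
$$T=\max(T_{\chi_1},T_{\chi_2}),\qquad\theta=1+T/\log X .$$
The factor $\theta$ accounts for a possible exceptional zero, and it cancels in the end. We have $T\ll X$ [MV, Corollary 11.12]. In Case I, Landau's theorem [MV, Theorem 11.7] gives $\min_iT_{\chi_i}\ll\log X$.

The Weil height satisfies $\operatorname{ht}(x_i)+1\gg\log|d_i|$ [BHK, §4]. The Chowla–Selberg formula, Faltings' isogeny estimate and the inequality $\operatorname{ht}\ge12h_{\rm Fal}-O(1)$ also give $\operatorname{ht}(x_i)\ge6\frac{L'}{L}(1,\chi_i)-O(\log|d_i|)$. Together these give
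$$1+\max_i\operatorname{ht}(x_i)\gg\log X+T=\theta\log X.\tag{2.4}$$

## 3. Maximal orders containing two elements

For elements $\alpha,\beta$ of an order in a quaternion algebra, put
$$q(r,s)=\operatorname{tr}(r\alpha+s\beta)^2-4\operatorname{nrd}(r\alpha+s\beta)=d_\alpha r^2+2trs+d_\beta s^2,$$
$$m=\operatorname{nrd}(\alpha\beta-\beta\alpha)=\frac{d_\alpha d_\beta-t^2}4 .$$
Suppose $m\ne0$. Then $1,\alpha,\beta,\alpha\beta$ span an order of reduced discriminant $m$. Its multiplication table is determined by $t$ and the traces and norms of $\alpha,\beta$.

Fix $\ell$, and write $v=v_\ell(m)$ and $k=v_\ell(\gcd(d_\alpha,d_\beta,t))$. Consider the maximal orders $R\subset M_2(\mathbb Q_\ell)$ containing $\alpha$ and $\beta$. Call $R$ *regular* if $1,\alpha,\beta$ are linearly independent in $R/\ell R$. Part (d) below is a local form of a bound of Venkov and Pall; compare [ELMV].

**Lemma 2.**

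(a) *If $v=0$, there is only one $R$. If $v\le1$, every $R$ is regular.*

(b) *If $v\ge1$, there are at most two regular $R$. There are none unless $q$ is the square of a nonzero linear form modulo $\ell$.*

(c) *If $\ell$ is odd and $k=0$, there are at most $v+1$ orders $R$.*

(d) *There are $O((1+v)\ell^{\lfloor k/2\rfloor})$ orders $R$ in which $\alpha$ is nonscalar modulo $\ell$.*

*Proof.* If $v=0$, then $\alpha,\beta$ generate a maximal order. If $R$ is not regular, then $\alpha\beta-\beta\alpha\in\ell R$, so $v\ge2$. This proves (a).

Suppose $q$ represents a unit. After a change of basis, $d_\alpha$ is a unit. If $\mathbb Q_\ell(\alpha)$ is a field, then $\alpha$ lies in only one maximal order. Otherwise take $\alpha$ diagonal. The maximal orders containing it form a line in the Bruhat–Tits tree, and $m$ is a unit times $\beta_{12}\beta_{21}$. Those also containing $\beta$ form a segment with $v+1$ vertices. For $v\ge1$ exactly its two ends are regular, with $\beta$ upper triangular modulo $\ell$ at one end and lower triangular at the other. This proves (c).

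If $v\ge1$ and $R$ is regular, then $\alpha,\beta$ generate a proper subalgebra of $R/\ell R$ of dimension at least 3. It is a Borel subalgebra, and it is spanned by $1,\alpha,\beta$. So $q$ is, modulo $\ell$, the square of the difference of the diagonal entries, which is a nonzero linear form. The previous paragraph now gives (b).

For (d), take $j\ge0$ maximal such that
$$\beta=c'+c\alpha+\ell^j\gamma,\qquad\gamma\in R,\quad0\le c,c'<\ell^j.\tag{3.1}$$
Then $2j\le v$, $q(-c,1)=\ell^{2j}d_\gamma$, and $R$ is regular for the pair $(\alpha,\gamma)$. The content of the polynomial $q(-c,1)$ has valuation $k$, or possibly $k+1$ if $\ell=2$. So (2.1) leaves $O(\ell^{\lfloor k/2\rfloor})$ values of $c$ for each $j$. Taking traces in (3.1) leaves at most two values of $c'$. Finally, (a) and (b) leave at most two orders. ∎

## 4. Coincidences and their parameters

In §§4–7 we allow $x_1=x_2$. Let $E_i/\overline{\mathbb Q}$ have invariant $x_i$, with its CM normalized by the action on the Lie algebra. *Conjugate pairs* are the members of the orbit of $(x_1,x_2)$ under $\operatorname{Gal}(\overline{\mathbb Q}/K_1K_2)$. Let $\mathfrak n$ be their number.

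### The size of the orbit

Let $H_i=K_i(x_i)$ be the ring class field, which is generalized dihedral over $\mathbb Q$.

In Case I, $\operatorname{Gal}(H_1\cap H_2/\mathbb Q)$ is killed by 2. Indeed, an automorphism that is nontrivial on $K_i$ has trivial square on $H_i$. If $\sigma$ fixes $K_1K_2$, conjugate it by an automorphism fixing $K_2$ but not $K_1$. This inverts $\sigma$ on $H_1$ and preserves it on $H_2$. Also, $H_1\cap H_2$ is unramified at primes not dividing $g$. Hence $\mathfrak n\ge2^{-\omega(g)-1}h(d_1)h(d_2)$.

In Case II, $H_1\cap H_2$ is the ring class field of conductor $\gcd(f_1,f_2)$. The formula for class numbers of orders then gives $\mathfrak n\gg h(-D)$.

Put $\Pi=2^{-\omega(g)}P(X,\chi_1)P(X,\chi_2)$ in Case I and $\Pi=P(X,\chi)$ in Case II. The class number formula, (2.3) and Landau's theorem give
$$X^{-\varepsilon}\sqrt D\ll\Pi\sqrt D\ll\theta\,\mathfrak n.\tag{4.1}$$

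### The isogeny lattice

In Case II, let $\Lambda=\operatorname{Hom}(E_1,E_2)$, with a reduced basis $\psi_0,\psi_1$:
$$\deg(r\psi_0+s\psi_1)=Nr^2+Brs+N's^2.$$
The lattice $H_1(E_i,\mathbb Z)$ is locally free over $\operatorname{End}E_i$. So $\Lambda\otimes\mathbb Z_\ell$ is isomorphic to the larger of the two local orders, and its degree form is a unit times $\ell^{|v_\ell(f_1/f_2)|}$ times the norm. Hence $4NN'-B^2=D$ and $N\le\sqrt{D/3}$.

Call $\ell$ *degenerate* if it divides $\gcd(N,B,N')$, that is, if $v_\ell(f_1)\ne v_\ell(f_2)$. In Case I, put $N=1$ and call no prime degenerate. In both cases put
$$Y=\sqrt{D/N},\qquad\text{so that}\quad Y\ge\max(\sqrt N,X^{1/8}).$$

### Coincidences

In §§4–6, either $p=\infty$, or $p$ is a prime with $p\nmid f_1f_2$ that splits in neither $K_i$. Fix a place of $\overline{\mathbb Q}$ above $p$.

For finite $p$, a *coincidence* of a conjugate pair $(E_1^\sigma,E_2^\sigma)$ is an isomorphism $\varphi$ of their supersingular reductions. For $p=\infty$, it is an orientation-preserving isomorphism $\varphi$ of their homology lattices. In both cases we require that $\varphi$ is not induced by an isomorphism $E_1^\sigma\to E_2^\sigma$.

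Let $R$ be the endomorphism ring of the source of $\varphi$. It is a maximal quaternion order. We attach to $\varphi$ two elements $\alpha,\beta\in R$ and a *parameter* $z$.

*Case I.* Put $\alpha=\frac{d_1+\sqrt{d_1}}2$, $\beta=\varphi^{-1}\frac{d_2+\sqrt{d_2}}2\varphi$ and $z=b=\operatorname{tr}(\alpha\bar\beta)$. Then
$$(d_\alpha,t,d_\beta)=(d_1,\ D-2b,\ d_2),\qquad m=\frac{D-t^2}4\ne0.$$

*Case II.* Put $\alpha=\varphi^{-1}\psi_0^\sigma$, $\beta=\varphi^{-1}\psi_1^\sigma$ and $z=(a,b)=(\operatorname{tr}\alpha,\operatorname{tr}\beta)$. Then
$$(d_\alpha,t,d_\beta)=(a^2-4N,\ ab-2B,\ b^2-4N'),\qquad m=D-(N'a^2-Bab+Nb^2).$$
Equivalently, $m=D(1-\deg\lambda)$, where $\lambda\in\Lambda\otimes\mathbb Q$ has pairings $a,b$ with $\psi_0,\psi_1$. This $\lambda$ is the $K$-linear part of $\varphi$. So $m=0$ would force $\varphi=\lambda$.

In fact $m\ne0$, because *a $K$-linear isomorphism $\varphi$ is induced by an isomorphism of curves*. This is clear for $p=\infty$. For finite $p$, it suffices to show that $\Lambda$ is saturated among the homomorphisms of the reductions. At $\ell\ne p$ this holds because reduction is bijective on $\ell$-torsion. At $p$ it holds because no primitive vector of $\Lambda$ has degree divisible by $p^2$: otherwise $p$ would split or divide the conductor of $-D$. In particular $v_p(N)\le1$.

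For $\ell\neq p$ we have $R/\ell R=\operatorname{End}(E_1^\sigma[\ell])$. So $R\otimes\mathbb Z_\ell$ is *admissible* in the following sense.

*Case I.* Both $\alpha$ and $\beta$ are nonscalar modulo $\ell$. For odd $\ell\mid g$ there is also a genus condition. The elements $u=2\alpha-d_1$ and $u'=2\beta-d_2$ are nonzero nilpotents modulo $\ell$, say $uP=a_1\det(P,P_1)P_1$ and $u'P=a_2\det(P,P_2)P_2$ on $\mathbb F_\ell^2$. We require $(\frac{a_1a_2}\ell)=\kappa_\ell$. Here $\kappa_\ell=1$ if the Weil pairings $e_\ell(P,\sqrt{d_i}P)$ take the same set of values on $E_1[\ell]$ and on $E_2[\ell]$, and $\kappa_\ell=-1$ otherwise. This sign is the same for all conjugate pairs.

*Case II.* The elements $\alpha,\beta$ are linearly independent modulo $\ell$. If $\ell$ is degenerate, they span a plane of singular matrices, so they have either a common kernel or a common image. We require the alternative that holds for $\psi_0,\psi_1$ on $E_1[\ell]$.

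The parameter $z$ determines the quaternion algebra together with $\alpha,\beta$. Let $\nu_\ell(z)$ be the number of admissible maximal orders in its completion at $\ell$, taken to be 0 if that completion is not split. Then
$$\#\{\text{conjugate pairs having a coincidence with parameter }z\}\ll\prod_{\ell\ne p}\nu_\ell(z).\tag{4.2}$$

To prove this, note first that the product bounds the number of possible $R$. Next, $\alpha,\beta$ determine both CM actions. In Case II this is because $\alpha^{-1}\beta$ and $\beta\alpha^{-1}$ are the two images of the fixed element $\psi_0^{-1}\psi_1\in K\smallsetminus\mathbb Q$. For $p=\infty$, the triple $(R,\alpha,\beta)$ therefore determines the pair up to complex conjugation. For finite $p$, at most two supersingular curves have endomorphism ring $R$, and $|\operatorname{Aut}R|=O(1)$. Each curve with its CM action has at most one lift of the given discriminant, by the italicized statement above. This proves (4.2).

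## 5. A first count

**Lemma 3.** *For $\ell\ne p$ we have $\nu_\ell\le w_\ell^*:=C(1+v)\ell^{\lfloor k/2\rfloor}$. If $\ell\nmid m$ or $\ell$ is degenerate, then $\nu_\ell\le1$.*

*Proof.* By Lemma 2(a,d), only the degenerate case needs proof. There an admissible order is regular, since a plane of singular matrices does not contain 1. Change basis so that $\operatorname{tr}\alpha$ is a unit and $\ell\mid\operatorname{tr}\beta$. Diagonalize $\alpha$, so that $\alpha\equiv\operatorname{diag}(*,0)$. The diagonal of $\beta$ then vanishes modulo $\ell$. Of the two ends of the segment in Lemma 2, one gives a common kernel and the other a common image. Only one is admissible. ∎

Let $\Omega=\{z:0<|m|\le D\}$. For finite $p$, every coincidence has $0<m\le D$. The set $\Omega$ lies on $O(\sqrt N)$ *lines*: a single line in Case I, and the lines $a=\text{const}$ with $a^2\le8N$ in Case II. On each line $b$ is confined to an interval of length $O(Y)$, and $m=F(b)$ is a quadratic polynomial with leading coefficient $-N$.

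For nondegenerate $\ell$ we need two facts.

**(F1)** *The condition $k\ge i$ confines $z$ to $O(1)$ classes modulo $\ell^i$. It forces $\ell^i\mid4D$ and $\ell^{2i}\mid4m$.*

**(F2)** *Let $c_\ell$ be the valuation of the content of $F$. Then $c_\ell=0$ unless we are in Case II and $\ell\mid D$. In that case $c_\ell\le v_\ell(\gcd(N,a^2))$.*

Both are clear in Case I. In Case II, $k\ge i$ means that $a^2\equiv4N$, $ab\equiv2B$ and $b^2\equiv4N'$ modulo $\ell^i$. After a change of basis making $N$ a unit, (F1) follows. For (F2), the content is $\gcd(N,Ba,B^2+N'a^2)$. If $\ell$ divides it, then $\ell\mid B$, so $\ell\mid D$ and $\ell\nmid N'$. To get $c_\ell\le2v_\ell(a)$, use the second entry if $v_\ell(B)\le v_\ell(a)$ and the third otherwise.

**Lemma 4.**

(a) *If $\Omega'\subset\Omega$ has at most $\xi\sqrt D$ elements, the proportion of conjugate pairs having a coincidence with parameter in $\Omega'$ is $\ll\theta X^\varepsilon\xi^{1/2}$.*

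(b) *If $e$ has no degenerate prime factor, then $\#\{z\in\Omega:e\mid m\}\ll X^\varepsilon\sqrt D\,(e^{-1/2}+Y^{-1})$.*

(c) *For $0<\rho\le1$, $\#\{z\in\Omega:|m|\le\rho^2D\}\ll\sqrt D\,(\rho+Y^{-1})$.*

*Proof.* (a) Let $G(z)=\prod\ell^k$, the product being over nondegenerate primes. Lemma 3 gives $\prod\nu_\ell\ll X^\varepsilon G^{1/2}$. By (F1),
$$\sum_{z\in\Omega}G(z)\ll X^\varepsilon\sum_{e\mid4D,\ e\le2\sqrt D}e\Big(1+\frac{\sqrt N}e\Big)\Big(1+\frac Ye\Big)\ll X^{2\varepsilon}\sqrt D.$$
Now apply Cauchy–Schwarz, (4.2) and (4.1).

(b) We may assume $e\le D$. By (2.1) and (F2), a line contains $\ll X^\varepsilon(Y\gcd(N,a^2)^{1/2}e^{-1/2}+1)$ such points, where the gcd is 1 in Case I. Moreover,
$$\sum_a\gcd(N,a^2)^{1/2}\ll\sum_{n\mid N}\sqrt n\,\big(\sqrt{N/n}+1\big)\ll X^\varepsilon\sqrt N.$$

(c) On each line the condition defines at most two intervals, of length $O(\rho Y)$. ∎

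## 6. The sharp count

The main step is to remove the factor $X^\varepsilon$ for the condition $p^i\mid m$. Put $\eta=1/2000$.

**Proposition 5.** *Let $p$ be finite and $i\ge1$. The proportion of conjugate pairs having a coincidence with $p^i\mid m$ is $\ll\theta(\Gamma+X^{-\eta})$. Here $\Gamma=p^{-\lceil i/2\rceil}$ if $p\nmid X$, and $\Gamma=p^{-i/4}$ if $p\mid X$.*

*Proof.* We may assume that $X$ is large and $p\le X$. Call $\ell$ *good* if $\ell\nmid2pX$, and *bad* if it divides $2pX$ and is nondegenerate. At degenerate primes we use $\nu_\ell\le1$.

**Step 1: majorants at good primes.** Let $\ell\mid m$ be good. Then $q$ is $d_1$ times the square of a nonzero linear form modulo $\ell$. In Case I this is clear. In Case II we have $\deg\lambda\equiv1$, so for $\psi\in\Lambda$,
$$q(\psi)\equiv\langle\lambda,\psi\rangle^2-4\deg\lambda\,\deg\psi=-D\det(\lambda,\psi)^2 .$$
Lemma 2 now gives $\nu_\ell\le f(\ell^v)$, where $f(\ell)=1+\chi_1(\ell)$ and $f(\ell^v)=v+1$ for $v\ne1$.

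**Step 2: majorants at bad primes.** Put $w_p=\mathbf 1[p^i\mid m]$. For bad $\ell\ne p$ we define $w_\ell\ge\nu_\ell$ as follows.

If $\ell\nmid m$, put $w_\ell=1$, except in Case I with $\ell\mid g$ odd. There $2t=\operatorname{tr}(uu')\equiv-a_1a_2\det(P_1,P_2)^2$, so we may take $w_\ell=\mathbf 1[(\frac{-2t}\ell)=\kappa_\ell]$.

If $\ell\mid m$, there are three possibilities.

(i) *Either $\ell=2$, or Case II holds and $k\ge1$.* Take $w_\ell=w_\ell^*$.

(ii) *The prime $\ell$ is odd and $k=0$.* Take $w_\ell=1+(\frac q\ell)$, where $(\frac q\ell)$ is the common Legendre symbol of the nonzero values of $q$ modulo $\ell$.

By Lemma 2(b), it suffices to check that admissible orders are regular. Modulo $\ell$, the span of $\alpha,\beta$ contains an element of nonzero discriminant. It also contains a nonscalar element of discriminant zero. In Case I this is $\alpha$ or $\beta$. In Case II it is the element $\zeta\ne0$ corresponding to the radical of the degree form, since $\det\zeta\equiv0$ and $m\equiv(\text{unit})\operatorname{tr}(\zeta)^2$. These two elements and 1 are independent.

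(iii) *Case I holds, $\ell$ is odd and $k\ge1$.* In (3.1) we have $j\ge1$, by Lemma 2(b). So $u'\equiv cu$ and $(\frac c\ell)=\kappa_\ell$. The pair $(\alpha,\gamma)$ has middle coefficient $t'=(t-cd_1)/\ell^j$. By Lemma 2(a,b), it has at most one regular order if $\ell\nmid t'$, and at most $1+(\frac{d_\gamma}\ell)$ if $\ell\mid t'$. With $q_c=d_1c^2-2tc+d_2$, we may therefore take
$$w_\ell=\sum_{1\le j\le v/2}\ \sum_{\substack{0<c<\ell^j\\(c/\ell)=\kappa_\ell}}\mathbf 1[\ell^{2j}\mid q_c]\left(1+\mathbf 1[\ell^{j+1}\mid t-cd_1]\Big(\frac{q_c/\ell^{2j}}\ell\Big)\right).\tag{6.1}$$

**Step 3: truncation and sieve.** Let $e(z)$ be the part of $m$ composed of bad primes. It takes $O(X^\varepsilon)$ values. By Lemma 4(a,b), parameters with $e(z)>Y^{1/50}$ account for a proportion $\ll\theta X^\varepsilon Y^{-1/200}\ll\theta X^{-\eta}$.

On a fixed line put
$$W(b)=\mathbf 1[m>0]\ \mathbf 1[e(z)\le Y^{1/50}]\prod_{\ell\text{ bad}}w_\ell .$$
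We check the hypothesis of Lemma 1, with $\mathcal P$ the set of good primes. The condition $m>0$ defines an interval of length $O(Y)$. Fix the value $e=e(z)$.

The factors at $\ell\mid e$, together with the conditions $v_\ell(m)=v_\ell(e)$, form a function of $b$ modulo $e^3$ of size $O(Y^\varepsilon e)$. At each other bad prime, the factor $\mathbf 1[\ell\nmid m]w_\ell$ has one of three forms: zero; 1 minus the indicators of at most two residue classes; or $\frac12\big(\mathbf 1[\ell\nmid t]+\kappa_\ell(\frac{-2t}\ell)\big)$.

Expanding these factors gives $O(Y^\varepsilon)$ terms. Jacobi symbols occur only in Case I, with modulus dividing $g\le Y$ and coprime to the other moduli. Apply the Pólya–Vinogradov inequality to them and sum over $e$. The hypothesis of Lemma 1 follows, with error $O(Y^{1/2+5/50+\varepsilon})$ and
$$Z\ll Y\prod_{\ell\text{ bad}}\mu_\ell .$$
Here $\mu_\ell$, for bad $\ell$, denotes the mean of $w_\ell$ over $b\in\mathbb Z_\ell$. Hence
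$$\sum_bW(b)f(m)\ll Y\prod_{\ell\text{ bad}}\mu_\ell\prod_{\substack{\ell\le Y\\ \ell\text{ good}}}\mu_\ell+Y^{7/8}.\tag{6.2}$$
By (4.1), the terms $Y^{7/8}$ from all lines are acceptable. By (4.1) and (4.2), it remains to show that the main terms sum to $O(\Gamma\Pi\sqrt D)$.

**Step 4: the mean of $w_\ell^*$.** On a line, the set $k=j$ has density $O(\ell^{-j})$, by (F1). The set $v\ge c_\ell+n$ has density at most $2\ell^{-n/2}$, by (2.1). Splitting at $n=2j$ shows that $(1+v)\mathbf 1[k=j]$ has mean $\ll(1+c_\ell+j)\ell^{-j}$. Therefore
$$\operatorname{mean}\big(w_\ell^*\mathbf 1[k\ge1]\big)\ll\frac{1+c_\ell}\ell,\qquad\operatorname{mean}(w_2^*)\ll1+c_2 .\tag{6.3}$$

**Step 5: Case I.** By (2.1) and (6.3), $\mu_p\le2p^{-\lceil i/2\rceil}$ and $\mu_2\ll1$.

At a good prime, $F$ has $1+\chi_1\chi_2(\ell)$ roots, all simple. At an odd $\ell\ne p$ dividing exactly one $d_i$, it has one root, and (ii) applies there. In both situations
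$$\mu_\ell=1+\frac{\chi_1(\ell)+\chi_2(\ell)}\ell+O(\ell^{-2}).$$

Now let $\ell\mid g$ be odd, with $\ell\ne p$. The values $\ell\nmid t$ contribute $\frac12(1-\frac1\ell)$ to $\mu_\ell$. For fixed $j,c$ in (6.1), the condition $\ell^{2j}\mid q_c$ defines one class of $t$ modulo $\ell^{2j}$. On this class, $t-cd_1$ is constant modulo $\ell^{j+1}$, and $q_c/\ell^{2j}$ is equidistributed modulo $\ell$. So that term has mean $\ell^{-2j}$, and
$$\mu_\ell\le\tfrac12\Big(1-\frac1\ell\Big)\sum_{j\ge0}\ell^{-j}=\tfrac12 .$$
The main term of (6.2) is thus $O(\Gamma\Pi\sqrt D)$.

**Step 6: Case II, on one line.** Only lines with $d_a:=a^2-4N<0$ contain points with $m>0$. Let $\chi_a=(\frac{N^2d_a}{\cdot})$, a nonprincipal character. For $\ell\nmid2pd_a$ we claim that
$$\mu_\ell=1+\frac{\chi(\ell)+\chi_a(\ell)}\ell+O(\ell^{-2}).$$

- If $\ell$ is good, then $F$, which has discriminant $-Dd_a$, has $1+\chi\chi_a(\ell)$ roots, all simple.
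- If $\ell$ is bad and $\ell\nmid N$, then $F$ has one root, where $w_\ell=1+\chi_a(\ell)$.
- If $\ell$ is bad and $\ell\mid N$, then $F\equiv-N'a^2$ has no root.

This proves the claim. At degenerate primes both characters vanish, in agreement with our factor 1.

For nondegenerate $\ell\mid2d_a$ with $\ell\ne p$, we claim that $\mu_\ell\le1+O((1+v_\ell(d_a))/\ell)$. For good $\ell$ this follows from (2.1). For $\ell=2$, and for the contribution of $k\ge1$, it follows from (6.3) and (F2). It remains to see that $k=0$ contributes at most $1+O(1/\ell)$ at odd bad $\ell$. If $\ell\nmid N$, then $F$ has just one root. If $\ell\mid N$, then $w_\ell=1+(\frac{b^2-4N'}\ell)$ wherever $k=0$, and this symbol has mean $-1/\ell$.

The main term of (6.2) is therefore
$$\ll Y\,\Pi\,\mu_p(a)\,P(X,\chi_a)\,M(a),\qquad M(a)=\prod_{\ell\mid d_a}\Big(1+\frac{Cv_\ell(d_a)}\ell\Big).$$

**Step 7: Case II, summing over lines.** Put $V=2\sqrt N$. By Hölder's inequality it suffices to prove
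$$\sum_{|a|<V}\mu_p(a)^2\ll\Gamma^2V,\qquad\sum_{|a|<V}M(a)^4\ll V,\qquad\sum_{|a|<V}P(X,\chi_a)^4\ll V.$$

For the first bound, $\mu_p(a)\le2p^{-\lceil i/2\rceil}$ when $c_p=0$. If $c_p>0$, then $p$ divides $X$, $N$ and $a$, and $c_p=v_p(N)=1$. There are $O(V/\sqrt p)$ such lines, and on them $\mu_p(a)^2\ll p^{1-i}$. They contribute $\ll Vp^{1/2-i}\le\Gamma^2V$.

The second bound is Lemma 1 for the polynomial $a^2-4N$, with $W$ the indicator of $|a|<V$. The local means are $1+O(\ell^{-2})$.

For the third, $\chi_a$ has modulus at most $V^6$, so (2.3) gives $P(X,\chi_a)\ll P(V,\chi_a)$. Let $h_a$ be the multiplicative function supported on odd squarefree integers with $h_a(\ell)=4(1+\chi_a(\ell))$. Then
$$P(V,\chi_a)^4(\log V)^4\ll\prod_{2<\ell\le V}\Big(1+\frac{h_a(\ell)}\ell\Big)\ll\sum_{n\le V}\frac{h_a(n)}n .$$
For the last inequality, restrict the product to $\ell\le V^{1/C}$ and apply Markov's inequality to $\log n$. The mean of $h_a(\ell)$ over $a$ modulo $\ell$ is at most 4. So $\sum_{|a|<V}h_a(n)\ll4^{\omega(n)}V$ for $n\le V$. Since $\sum_{n\le V}4^{\omega(n)}/n\ll(\log V)^4$, the third bound follows. ∎

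## 7. The contribution of one prime

Now let $p$ be any prime, and fix a place above it with valuation $v_p(p)=1$. Work over the integers $\mathcal O$ of a large finite extension of $\widehat{\mathbb Q_p^{\rm unr}}$, where the curves have good reduction.

Let $\varphi$ be an isomorphism of the reductions that does not lift to $\mathcal O$. Its *depth* $\operatorname{dep}\varphi$ is the largest $v_p(\varpi)$ such that $\varphi$ lifts modulo $\varpi$. Define
$$\lambda_p(x_1,x_2)=\frac{\log p}{\mathfrak n}\sum_{\text{conjugate pairs}}\ \max_\varphi\operatorname{dep}\varphi,$$
where an empty maximum is 0. For $x_1\ne x_2$, [GZ, Proposition 2.3] states that
$$v_p(x_1-x_2)=\tfrac12\sum_\varphi\operatorname{dep}\varphi,\qquad\text{so}\quad v_p(x_1-x_2)\le12\max_\varphi\operatorname{dep}\varphi.\tag{7.1}$$

We also use the following fact:
$$\text{if a nonzero multiple of }\varphi\text{ lifts, then }\operatorname{dep}\varphi\le\frac1{p-1}.\tag{7.2}$$
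Otherwise $\varphi$ would lift modulo an ideal with topologically nilpotent divided powers. By Grothendieck–Messing theory [Me], the obstruction to lifting further is additive and lies in a torsion-free $\mathcal O$-module. So $\varphi$ itself would lift.

Statement (7.2) covers ordinary reductions. In that case $K_1=K_2$, and $\Lambda$ has finite index among the homomorphisms of the reductions.

**Lemma 6.** *Suppose $p\nmid f_1f_2$. Then $\lambda_p\ll\theta\,(p^{-1}\log p+X^{-\eta/2})$ if $p\nmid X$, and $\lambda_p\ll\theta\,(p^{-1/4}\log p+X^{-\eta/2})$ if $p\mid X$.*

*Proof.* By (7.2) we may assume that the reductions are supersingular. If $\varphi$ lifts modulo $\varpi$, so do $\alpha$ and $\beta$. Their commutator acts as zero on the rank-one Lie algebra, and its square is $-m$. Hence $\operatorname{dep}\varphi\le v_p(m)$. Now sum Proposition 5 over $i\le\log X/\log p$. ∎

**Lemma 7.** *Suppose $p\mid f_1f_2$. If $v_p(f_1)\ne v_p(f_2)$, then $\lambda_p\le\frac{\log p}{p-1}$. If both valuations equal $r$, then*
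$$\lambda_p(x_1,x_2)\le\frac{\log p}{p-1}+\lambda_p(x_1',x_2')$$
*for certain singular moduli $x_i'$ of discriminants $d_i/p^{2r}$.*

*Proof.* Again we may assume supersingular reduction. Use $\varphi$ to view both curves as deformations of one curve, with coordinates $\tau_1,\tau_2$ on its universal deformation space $\operatorname{Spf}W(\overline{\mathbb F}_p)[[\tau]]$. Then $\operatorname{dep}\varphi=v_p(\tau_1-\tau_2)$.

The formal group of $E_i$ is a quasi-canonical lift of level $r_i=v_p(f_i)$. By [Gr, Proposition 5.3], for $r_i\ge1$,
$$v_p(\tau_i)=\frac1{(p+1)p^{r_i-1}}\quad(p\text{ inert}),\qquad v_p(\tau_i)=\frac1{2p^{r_i}}\quad(p\text{ ramified}).$$
For $r_i=0$ we have $v_p(\tau_i)\ge\frac12$. If $v_p(\tau_1)\ne v_p(\tau_2)$, then $\operatorname{dep}\varphi\le1/(p+1)$. This always happens when $r_1\ne r_2$.

Suppose the two valuations agree, so that $r_1=r_2=r$. Apply to each curve the unique $p$-isogeny that divides its conductor by $p$. Both isogenies reduce to Frobenius, so $\varphi$ induces an isomorphism of the new reductions. Let $\tau_i'$ be the new coordinates. They satisfy $v_p(\tau_i')>v_p(\tau_i)$.

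By the Kronecker congruence [KM, §13.4], in suitable coordinates both points $(\tau_i,\tau_i')$ are zeros of one integral power series
$$\Psi(\tau,\tau')\equiv(\tau'-\tau^p)(\tau-\tau'^{\,p})\pmod p.$$
Subtracting the two equations gives $(\tau_1'-\tau_2')A_1=(\tau_1-\tau_2)A_2$. Here $A_2\in\mathcal O$, and $A_1$ is $\tau_1$ plus terms of larger valuation. Thus
$$v_p(\tau_1-\tau_2)\le v_p(\tau_1'-\tau_2')+p^{-r}.$$

After $r$ steps we reach curves with invariants $x_i'$ and an isomorphism $\varphi'$ of their reductions. The total loss is at most $1/(p-1)$. If $\varphi'$ lifts, then so does $p^r\varphi$, and (7.2) applies. Otherwise $\operatorname{dep}\varphi\le\operatorname{dep}\varphi'+1/(p-1)$. The map $(x_1,x_2)\mapsto(x_1',x_2')$ is Galois equivariant, so averaging proves the lemma. ∎

## 8. Proof of Theorem A

Let $x_1\ne x_2$. Since $\omega(x_1-x_2)\ge1$ by [Li], we may assume that $X$ is large. Let $\mathcal L$ be the average of $\log|\sigma(x_1-x_2)|$ over $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$. The full Galois orbit is a union of orbits of the kind studied above. Our bounds depend only on $d_1,d_2$, so they apply to it as well.

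**Lower bound.** Let $\rho$ be the minimum of 1 and the hyperbolic distance between $z_1$ and $z_2$ in $\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$. Then
$$\log|j(z_1)-j(z_2)|\ge\max_i\log^+|j(z_i)|+3\log\rho-O(1).$$
On compact sets this holds because $j$ has ramification index at most 3. Near the cusp it holds because $1/j$ and $e^{2\pi iz}$ are both local coordinates.

A conjugate pair with $\rho<1$ has a coincidence at $\infty$ realizing this distance. In Case I it has $t=-\sqrt D\cosh\rho$. In Case II it has $\deg\lambda=\cosh^2(\rho/2)$. In both cases $1\le|m|\le\rho^2D$, and so $\rho\ge X^{-1/2}$.

Fix $0<\varepsilon_0\le1/8$. By Lemma 4(a,c), the proportion of pairs with $\rho\le X^{-\varepsilon_0}$ is $\ll\theta X^{-\varepsilon_0/3}$. Consequently
$$\mathcal L\ge\max_i\operatorname{ht}(x_i)-3\varepsilon_0\log X-O(1+\theta X^{-\varepsilon_0/3}\log X).$$
Take $\varepsilon_0$ to be a sufficiently small absolute constant. Then (2.4) gives
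$$\mathcal L\gg\theta\log X.\tag{8.1}$$

**Upper bound.** Let $S$ be the set of primes dividing the norm of $x_1-x_2$, and put $s=|S|$. By the product formula and (7.1), $\mathcal L\le12\sum_{p\in S}\lambda_p$, with $\lambda_p$ now averaged over the full orbit. By Lemma 6, the primes $p\nmid X$ contribute
$$\ll\theta\Big(\sum_{p\in S}\frac{\log p}p+sX^{-\eta/2}\Big)\ll\theta\big(\log(2+s)+sX^{-\eta/2}\big).$$

For $p\mid X$, Lemmas 6 and 7 give
$$\lambda_p\ll\Big(1+\frac T{\log X_p}\Big)\big(p^{-1/4}\log p+X_p^{-\eta/2}\big).$$
Here $X_p=X/p^{4r}$ in the second case of Lemma 7, and $X_p=X$ otherwise. The number $T$ is unchanged, because it depends only on the fields.

The primes with $X_p\ge X^{1/2}$ contribute $\ll\theta(\log X)^{3/4}$, since $\sum_{p\mid X}p^{-1/4}\log p\ll(\log X)^{3/4}$. At most one prime has $X_p<X^{1/2}$. As $T\ll X_p$, it contributes $O(1+T/\log T)$. Both contributions are $o(\log X+T)=o(\theta\log X)$, uniformly and effectively.

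Comparing with (8.1) and cancelling $\theta$, we obtain
$$\log X\ll\log(2+s)+sX^{-\eta/2}$$
for large $X$. Hence $s\gg X^\delta$ for an effective absolute $\delta>0$. ∎

## 9. Proof of Theorem B

For $|t|<\sqrt X$ with $t\equiv X\pmod2$, put $m=(X-t^2)/4$. The elements $\alpha,\beta$ of Case I generate an order of reduced discriminant $m$ in the definite algebra $\mathbb B_t=(d_1,-m)_{\mathbb Q}$.

If $p\mid J$, then two curves of discriminants $d_1,d_2$ have isomorphic reductions above $p$. These are supersingular, because $K_1\ne K_2$. So $p$ is the unique finite ramified prime of some $\mathbb B_t$ with $t\ge0$. This gives the upper bound.

For the lower bound, assume (Z) and fix $0<\varepsilon<1/6$. Choose a class of $t$ modulo 32 as follows. If $X\not\equiv1\pmod8$, choose it so that $m$ is odd. If $X\equiv1\pmod8$, choose $t^2\equiv X+16\pmod{32}$, so that $v_2(m)=2$. In both cases $\mathbb B_t$ splits at 2.

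Sift the $t\in(0,\sqrt X)$ in this class by the odd primes $\ell$ with $\ell\mid X$ or $\chi_1(\ell)=\chi_2(\ell)=-1$, removing $t$ when $\ell\mid m$. The density removed is $\varrho(\ell)=1/\ell$ for $\ell\mid X$, and otherwise
$$\varrho(\ell)=\frac{(1-\chi_1(\ell))(1-\chi_2(\ell))}{2\ell}.$$
Put $V_0=\exp\sqrt{\log X}$. By (Z) and the explicit formula for $\chi_1$, $\chi_2$ and $\chi_1\chi_2$, uniformly in $d_1,d_2$,
$$\sum_{V\le\ell<V'}\varrho(\ell)=\tfrac12\log\frac{\log V'}{\log V}+O\Big(\frac1{\log V}\Big)\qquad(V'>V\ge V_0).\tag{9.1}$$

First sift by the primes below $V_0$. Let $n\le\sqrt X$ be a squarefree product of the remaining sifting primes. By the fundamental lemma [FI, Chapter 6], with level $X^{\varepsilon/4}$, the number of survivors with $n\mid m$ is
$$\varrho(n)Z\big(1+O(e^{-c\sqrt{\log X}})\big)+O(X^{\varepsilon/3}),$$
where $c=c(\varepsilon)>0$ and $Z\gg\sqrt X/\log X$. So the survivors have level of distribution $X^{1/2-\varepsilon/2}$.

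By (9.1), the remaining sieve has dimension $\frac12$. Iwaniec's half-dimensional sieve has sifting limit 1 [FI, Theorem 11.13]. That is, it gives a lower bound of the expected order whenever the level is at least a fixed power greater than 1 of the sifting range. Sifting up to $X^{1/2-\varepsilon}$ therefore leaves $\gg_\varepsilon\sqrt X/(\log X)^2$ values of $t$. Discard the $O(X^\varepsilon)$ values divisible by a prime factor of $X$ beyond that range. The rest have $\gcd(m,X)=1$.

For each such $t$, every finite prime ramified in $\mathbb B_t$ divides $m$ and is at least $X^{1/2-\varepsilon}>m^{1/3}$. There are at most two such primes, and their number is odd. So there is exactly one, say $p$.

Choose a maximal order $R\ni\alpha,\beta$. By Deuring's correspondence, it is the endomorphism ring of a supersingular curve in characteristic $p$. The orders $\mathbb Z[\alpha]$ and $\mathbb Z[\beta]$ are optimally embedded in $R$. At $\ell\nmid m$ this holds because $1,\alpha,\beta,\alpha\beta$ is a local basis, and at $\ell\mid m$ because $\ell\nmid X$. By Deuring's lifting theorem, the curve has lifts of discriminants $d_1$ and $d_2$. Hence $p\mid J$.

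Each $p\ge X^{1/2-\varepsilon}$ divides $m$ for only $O(X^\varepsilon)$ values of $t$. Therefore $\omega(J)\gg_\varepsilon X^{1/2-2\varepsilon}$. ∎
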